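# Tight bounded-depth lower bounds for small-distance connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed depth $D\ge2$ and every $k$ up to a small power of $n$, we show that deciding whether two vertices are within distance $k$ has circuit complexity $n^{\Theta(k^{1/\lfloor D/2\rfloor})}$. Repeated squaring is therefore optimal. For the product of $k$ permutations of $[n]$, the complexity is $n^{\Theta(k^{1/(D-1)})}$. For growing depth, we prove the bound $n^{\Omega(k^{\Omega(1/D)})}$ for all $k\le n$ and $D\le\delta\log n/\log\log n$. We also extend Rossman's $n^{\Omega(\log k)}$ formula bound from $k\le\log\log n$ to all $k\le n$. The resulting depth bounds for polynomial size cannot be improved by more than a constant factor without a super-polynomial lower bound for unrestricted formulas.

## 1. Introduction

We study two problems.

- $\mathrm{CONN}_{n,k}$: does a given $n$-vertex graph, directed or undirected, have an $s$–$t$ path of length at most $k$?
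- $\mathrm{PERM}_{n,k}$: given permutations $\pi_1,\dots,\pi_k$ of $[n]$ as permutation matrices, is $\pi_k\circ\dots\circ\pi_1(1)=1$?

Repeated squaring gives circuits of size $n^{O(k^{1/d})}$. Their depth is $2d$ for CONN [COST16] and $d+1$ for PERM [Ros24]. Both problems have formulas of size $n^{O(\log k)}$ and depth $O(\log k)$.

### Previous lower bounds

Ajtai [Ajt89] proved that constant depth requires super-polynomial size when $k\to\infty$. The best previous quantitative bounds are the following.

- Beame, Impagliazzo and Pitassi [BIP98] proved that depth-$D$ circuits for PERM need size $n^{k^{\exp(-O(D))}}$, for $k\le\log n$.
- Rossman [Ros13] proved that formulas of depth $\log n/(\log\log n)^{O(1)}$ need size $n^{\Omega(\log k)}$, for $k\le\log\log n$. In that range, polynomial-size circuits therefore need depth $\Omega(\log k)$. He asked for the minimum depth for general $k$.
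- Chen, Oliveira, Servedio and Tan [COST16] proved that depth-$D$ circuits for CONN need size $n^{\Omega(k^{1/D}/D)}$, for $k\le n^{1/5}$. This gives depth $\Omega(\log k/\log\log k)$ for polynomial size. The exponent of $k$ is half that of the upper bound.
- Rossman [Ros24] proved that depth-$(d+1)$ formulas for PERM need size $n^{\Omega(dk^{1/(2d+O(1))})}$, for $k\le\log^*n$.

### New results

Throughout, $n$ is sufficiently large and $\delta>0$ is a small absolute constant.

**Theorem 1 (growing depth).** Let $2\le k\le n$. The following hold for both CONN and PERM.

(a) Every circuit of depth $D\le\delta\log n/\log\log n$ has size at least $n^{\delta k^{\delta/D}}$.

(b) If $2\le c\le\delta\log k$, no formula has both size at most $n^c$ and depth at most $\delta\log n/\log c$.

**Theorem 2 (repeated squaring is optimal).** Let $d\ge1$, $k\ge2$ and $k(\log n)^d\le n^{\delta/d}$. Every circuit of depth at most $2d+1$ for $\mathrm{CONN}_{n,k}$ has size at least $n^{\delta k^{1/d}/d}$.

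**Theorem 3 (permutations).** For every $d\ge1$ there is $\delta_d>0$ such that, for $2\le k\le n^{\delta_d}$, every circuit of depth at most $d+1$ for $\mathrm{PERM}_{n,k}$ has size at least $n^{\delta_dk^{1/d}}$.

At each fixed depth, Theorems 2 and 3 match the upper bounds up to a constant factor in the exponent of $n$. Theorem 1 has three immediate consequences for both problems.

1. Polynomial-size circuits need depth $\Omega(\min\{\log k,\ \log n/\log\log n\})$. This is tight for all $k\le n^{1/\log\log n}$, and answers Rossman's question in that range.
2. Formulas of depth $\delta\log n/\log\log n$ need size $n^{\Omega(\log k)}$ for all $k\le n$.
3. Polynomial-size formulas need depth $\Omega(\log n)$ whenever $k\to\infty$.

We do not separate $\mathsf{NC^1}$ from $\mathsf L$ or $\mathsf{NL}$, but consequences 1 and 3 are as strong as possible without doing so. Functions in $\mathsf{NC^1}$ have polynomial-size formulas of depth $O(\log n)$ and polynomial-size circuits of depth $O(\log n/\log\log n)$. A super-constant improvement of either consequence, for any $k$, would thus show that $\mathsf{NL}$ (for CONN) or $\mathsf L$ (for PERM) is not in nonuniform $\mathsf{NC^1}$.

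### Method and credit

We plant a path in random noise and use the low sensitivity of shallow circuits, following [Ros13]. We replace pathset complexity by direct top-down walks, in the spirit of Karchmer and Wigderson [KW90]. A walk either moves to a child that still depends on much of the path, or finds a detached piece of the path that some gate notices. Such a piece is indistinguishable from many noise pieces, so the second outcome is unlikely to occur often.

The formula decomposition in §3.2 is a variant of Spira's [Spi71]. The recursive graph in §4 is modelled on the skewed Sipser graphs of [COST16]. Section 5 uses layered restrictions as in [BIP98] and Razborov's encoding method [Raz95]. Its new ingredient is to cut the surviving paths before encoding.

## 2. Preliminaries

Circuits have AND and OR gates of unbounded fan-in. Their inputs are literals or constants. Depth is the largest number of gates on a path. The size of a circuit counts all its nodes, and the size of a formula counts its leaves. Logarithms are base 2.

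For $k\ge2$, both problems need size at least $n-2$. Indeed, a circuit must read the edge $sv$ for every $v\ne s,t$, or an entry in all but one column of the first matrix. After decreasing $\delta$, this handles every case in which the claimed exponent is bounded.

A *$p$-random restriction* independently leaves each variable free with probability $p$ and otherwise gives it a uniform value. We use one outside result, a strengthening of Håstad's switching lemma.

**Fact 4** ([HMS23, Theorem 1.1]). There is an absolute constant $C_0$ such that the following holds with
$$\Lambda(S,D)=C_0\bigl(32(1+\tfrac{\log S}{D})\bigr)^D .$$
If $f$ has a formula of size at most $S$ and depth at most $D$, then a $p$-random restriction of $f$ has decision-tree depth at least $q$ with probability at most $(p\Lambda(S,D))^q$.

The function $\Lambda$ is increasing in both arguments.

**Lemma 5.** Let $f$ be as in Fact 4, let $\Lambda\ge\Lambda(S,D)$, and let $q\ge1$ be an integer. A uniform input has at least $2\Lambda q$ sensitive coordinates with probability at most $2^{1-q}$.

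*Proof.* Choose a uniform input and free each coordinate with probability $p=1/(2\Lambda)$. If $2\Lambda q$ coordinates are sensitive, then at least $q$ of them are freed with probability at least $1/2$, since a binomial median is at least the floor of the mean. The restricted function then has decision-tree depth at least $q$. Apply Fact 4. ∎

## 3. Proof of Theorem 1

### 3.1 Hiding pieces of a path

Let $m$ be large and $k\le m^{1/1000}$. Take layers $V_0,\dots,V_k$ of $m$ vertices each, with $s\in V_0$ and $t\in V_k$. Edges from $V_{i-1}$ to $V_i$ are at *position* $i$. The problem $\mathrm{LAY}_{m,k}$ is to decide whether there is an $s$–$t$ path, under the promise that all in-degrees and out-degrees are at most 1.

Put $\rho=m^{1/100}$ and $R=\lceil m^{1/4}\rceil$. Let $x=(x_0,\dots,x_k)$ be a uniform $s$–$t$ path.

Independently, define a noise graph $B$. For each triple $1\le u<e<v\le k$, take $R$ independent uniform paths through $V_u,\dots,V_{v-1}$, said to have *type* $(u,e,v)$. Each has a fair bit, and its edge at position $e$ is present exactly when that bit is 1. Let $B$ be the union of all these paths.

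For a function $h$ and a set $K\subseteq[k]$ of *cuts*, write
$$h[K]=h\bigl(B\cup\{x_{i-1}x_i:i\notin K\}\bigr).$$
Write $K+e$ for $K\cup\{e\}$. A position $e$ is *sensitive for $h$ at $K$* if $h[K]\ne h[K+e]$.

The probability that two of the sampled paths, including $x$, share a vertex is at most $k(k^3R+1)^2/m=o(1)$. If no two do, call $(B,x)$ *clean*. In that case every position is sensitive at $\emptyset$ for any function solving LAY.

A *gap* of $K$ is a maximal interval of $[k]\setminus K$. It is *interior* if it is an open interval $(u,v)$ with $u,v\in K$. A *capture list* of length $r$ is a sequence $(h_j,K_j,e_j)_{j\le r}$ such that:

- $K_1\subseteq\dots\subseteq K_r$;
- $e_j$ lies in an interior gap of $K_j$ that is still a gap of $K_r$;
- these $r$ gaps are distinct.

The list is *realized* if each $e_j$ is sensitive for $h_j$ at $K_j$.

A formula of size $S$ and depth $D$ is *tame* if $\Lambda(mS,D+1)\le m^{1/50}$. A function is tame if it has a tame formula.

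**Lemma 6.** A fixed capture list of length $r$ with tame functions is realized with probability at most $m^{-r/5}$.

*Proof.* Let $(u_j,v_j)$ be the $j$th gap and let $y_j=(x_{u_j},\dots,x_{v_j-1})$. These paths occupy disjoint layers.

Modify the experiment by giving $y_j$ its own fair bit, which controls its edge at position $e_j$. Insert $y_j$ at a uniform index $i_j$ among the $R$ noise paths of type $(u_j,e_j,v_j)$. This produces a list $\mathcal L_j$ of $R+1$ independent, identically distributed entries. The lists and the indices are all independent.

Let $W_j$ be the graph with cuts $K_j$ in the modified experiment. Let $X_j$ be the set of indices in $\mathcal L_j$ at which flipping the bit changes $h_j(W_j)$. When all $r$ new bits are 1, we recover the original experiment. The probability we want is therefore at most
$$2^r\Pr[\,i_j\in X_j\text{ for all }j\,].$$

In $W_j$, the paths $y_1,\dots,y_j$ are cut off from the rest of $x$. They contribute to $W_j$ exactly as the other entries of their lists do. Hence $X_j$ does not depend on $i_1,\dots,i_j$. Reveal everything except the indices, and then reveal $i_r,\dots,i_1$ in that order. For any $\sigma$ this gives
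$$\Pr[\,i_j\in X_j\text{ and }|X_j|<\sigma\text{ for all }j\,]\le(\sigma/R)^r .$$

Now fix everything except the bits of $\mathcal L_j$. Each edge of $W_j$ is a constant or an OR of at most $m$ of these bits. Put $q=\lceil r\log m\rceil$ and $\sigma=2m^{1/50}q$. Tameness and Lemma 5 give $\Pr[|X_j|\ge\sigma]\le2m^{-r}$. Since $r\le k$, the total is at most
$$2^r\bigl((\sigma/R)^r+2rm^{-r}\bigr)\le m^{-r/5}.\qquad∎$$

### 3.2 Formulas

**Proposition 7.** Let $H\ge1$ be an integer with $k\ge2\cdot300^{2H}$. No tame formula of size at most $\rho^H$ solves $\mathrm{LAY}_{m,k}$.

*Proof.* Suppose $F$ is such a formula, of depth $D$. Tameness implies $D\le\log m$.

**Decomposition.** Consider a formula of size $S>\rho$ and depth at most $D$. Call a gate *heavy* if it has more than $S/\rho$ leaves below it. There are at most $\rho$ heavy gates at each depth.

Partition the non-heavy children of each heavy gate into groups of total size at most $S/\rho$, so that all but at most one of its groups have size greater than $S/(2\rho)$. There are at most $(D+2)\rho$ groups in all. Join each group by the AND or OR of its parent. The original formula is a function of the resulting formulas, each of size at most $S/\rho$ and depth at most $D$.

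Apply this recursively to $F$, splitting formulas of size at most $\rho$ into their leaves. We obtain a tree of tame functions, with height at most $H$ and at most $(D+2)\rho$ children per node. Each internal node is a function of its children. Each leaf depends on at most one variable.

**The walk.** Fix a clean $(B,x)$. We maintain a node of the tree, a set $K$, and a set $E$ contained in one gap of $K$. The invariant is that each $f\in E$ is sensitive at $K$ for some child $h_f$ of the node. Start at the root with $K=\emptyset$ and $E=[k]$.

We take $2H$ steps, each shrinking $E$ by a factor of at most 300. Thus $L=|E|\ge600$ before every step. There are two kinds of step.

*Descent.* Suppose some child $h$ has at least $L/100$ sensitive positions in $E$ at a set $K'$ obtained by adding at most two elements of $E$ to $K$. At least $L/300\ge2$ of these positions lie in one gap of $K'$. In particular, $h$ is not a leaf. Move to $h$, replace $K$ by $K'$, and let $E$ be those positions. Each is sensitive for a child of $h$, so the invariant holds.

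*Capture.* Suppose no descent is possible. Split $E$, in increasing order, into $E_1,\{e\},E_2,E_3$ with $|E_1|=|E_2|=\lceil L/5\rceil$. Then $|E_3|\ge L/2$. Choose $u\in E_1$ and $v\in E_2$ uniformly.

A position $f\in\{e\}\cup E_3$ remains sensitive for $h_f$ at $K+u+v$ unless one of the following four events occurs for $h_f$:

- $u$ is sensitive at $K$, or at $K+f$;
- $v$ is sensitive at $K+u$, or at $K+f+u$.

Each event has probability at most $1/20$, because no descent is possible. So $e$ fails to remain sensitive with probability at most $1/5$. More than half of $E_3$ fails with probability at most $2/5$. Choose $u,v$ avoiding both outcomes.

Add $u$ and $v$ to $K$, and record $(h_e,K,e)$. Replace $E$ by the surviving positions of $E_3$. All later cuts lie to the right of $v$, so $(u,v)$ remains a gap.

**Counting.** There are at most $H$ descents, so the walk produces a realized capture list of length $H$. Each step is described by its kind, one child, and at most three positions. Hence the list belongs to a fixed collection of at most
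$$\bigl(2(D+2)\rho(k+1)^3\bigr)^{2H}\le m^{0.03H}$$
lists. By Lemma 6, the probability that any of them is realized is $o(1)$. But $(B,x)$ is clean with probability $1-o(1)$, a contradiction. ∎

### 3.3 Circuits

For circuits we must cross a gate of large fan-in without paying separately to name a child for every capture. We use random subsets of its children instead.

**Proposition 8.** There is $\delta_0>0$ such that the following holds. Let $H,D\ge1$ be integers with $k\ge(20H)^{6D}$ and $D\le\delta_0\log m/\log\log m$. No circuit of size $S\le\rho^H$ and depth at most $D$ solves $\mathrm{LAY}_{m,k}$.

*Proof.* Suppose there is such a circuit. A *subgate* of a gate $g$ applies the operation of $g$ to a subset of its children. Subgates have formulas of size at most $S^D$. They are tame, since
$$\Lambda(mS^D,D+1)\le C_0(64H\log m)^{D+1}\le m^{1/50}.$$

For a gate $g$, let $N(K)$ be the set of children that take the controlling value at $K$. This value is 0 for AND and 1 for OR. Put $M(e,K)=N(K+e)\setminus N(K)$. Call $(K,e)$ *visible at $g$* if
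$$M(e,K)\ne\emptyset\quad\text{and}\quad|N(K)|\le2k\rho\,|M(e,K)|.$$

**Small families of subgates.** For each gate and each integer $1\le l\le\log S+2$, sample $\lceil\rho k^2\log^2m\rceil$ subgates, keeping each child independently with probability $2^{-l}$. This gives at most $m^{0.014}$ subgates per gate.

Suppose $(K,e)$ is visible, and put $\nu=|N(K)|+|M(e,K)|$. Choose $l$ with $1/(4\nu)<2^{-l}\le1/(2\nu)$. A sample at this rate misses $N(K)$ and meets $M(e,K)$ with probability at least
$$|M(e,K)|/(8\nu)\ge1/(24k\rho).$$
When this happens, $e$ is sensitive for the subgate at $K$.

There are at most $m^{2k}$ triples $(g,K,e)$. By a union bound and averaging, we can fix the families so that the following holds with probability $1-o(1)$ over $(B,x)$: for every visible pair $(K,e)$ at any gate, $e$ is sensitive at $K$ for a member of that gate's family. Fix a clean $(B,x)$ with this property. To *capture* an interior gap, we record a visible position in it, the current $K$, and such a subgate.

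**The walk.** We enter a node $g$ with cuts $K$ and a set $E$ of $L$ positions. These lie in one gap of $K$ and are all sensitive for $g$ at $K$. We start at the output with $K=\emptyset$ and $E=[k]$.

At a gate, let $j$ count the cut steps and $z$ the raise steps taken there, both defined below. Put
$$\theta=\rho^z,\qquad\alpha_j=(j+2)^{-2},\qquad a_j=\prod_{i<j}(1-\alpha_i)\ge\tfrac12,\qquad\mu_j=\frac{L}{256H(j+2)^4}.$$
We maintain four invariants:

1. $|N(K)|\le j\rho\theta$.
2. $|M(e,K)|\ge a_j\theta$ for every $e\in E$.
3. $|E|\ge a_j(1-\frac1{2H})^zL$.
4. The entry gap has been cut into $j+1$ gaps. Each meets $E$, has been captured, or is not interior. Captured gaps do not meet $E$.

If $N(K)\ne\emptyset$ on entry, any child in $N(K)$ is sensitive to all of $E$, and we immediately descend as below. Otherwise the invariants hold on entry. By invariants 1 and 2, $(K,e)$ is visible for every $e\in E$.

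We verify below that
$$L\ge512H(j+2)^5 \tag{1}$$
always holds. Call $e\in E$ *low* if $|M(e,K)|<\rho\theta$. Repeatedly perform the first applicable step among the following.

*Descend.* Suppose a child has at least $\mu_j$ sensitive positions in $E$ at $K'$, where $K'=K$ or $K'=K+e$ for some $e\in E$. At least $\mu_j/(j+2)$ of them lie in one gap of $K'$. These form the new set $E$.

First capture every interior gap of $K$ that meets the old $E$, except those containing the new $E$ or the added position $e$. Then enter the child with cuts $K'$.

*Raise.* Suppose at most $|E|/(2H)$ positions are low. Capture every interior gap that meets $E$ and does so only in low positions. Delete the low positions from $E$ and increase $z$ by one. The invariants persist.

After a raise, some $M(e,K)$ has size at least $\rho^z$. Hence $z\le H$, and invariant 3 always gives $|E|\ge L/4$.

*Cut.* Otherwise more than $L/(8H)$ positions are low. Call the smallest and largest elements of $E$ in each gap *extreme*. There are at most $2(j+1)$ of them. By (1), at least $L/(16H)$ low positions are not extreme. Choose one, $u$, uniformly.

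For $e\in E$ and $h\in M(e,K)$, say that $u$ *spoils* $(e,h)$ if $u$ is sensitive for $h$ at $K$ or at $K+e$. If $(e,h)$ is not spoiled, then $u\ne e$ and $h\in M(e,K+u)$. Since we could not descend, each pair is spoiled with probability at most $32H\mu_j/L=\alpha_j^2/8$.

Call $e$ *lost* if $(e,h)$ is spoiled for more than an $\alpha_j$ fraction of $h\in M(e,K)$. This has probability at most $\alpha_j/8$. With probability at least $3/4$, at most $\alpha_j|E|$ positions are lost and no extreme position is lost. Fix such a $u$.

Add $u$ to $K$, delete the lost positions from $E$, and increase $j$ by one. Invariant 1 persists because $u$ was low. Invariants 2 and 3 persist by the choice of $u$. Invariant 4 persists because the extreme positions survive.

**Termination.** Stop after $8DH$ cut steps in total, and capture all interior gaps that still meet $E$.

A gate at which we make $j$ cut steps reduces $L$ by a factor of at most $256H(j+2)^5$. By the AM–GM inequality, the product of these factors over at most $D$ gates, including the current one, is at most
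$$\bigl(256H(8H+2)^5\bigr)^D\le k/2.$$
This proves (1). It also shows that every node we enter has at least two sensitive positions, so we never reach an input. The walk therefore does complete $8DH$ cut steps.

A gate with $j$ cut steps contributes at least $j-3$ captures. Of its $j+1$ gaps, at most two are not interior and at most two are exempted on descent. We obtain a realized capture list of length $r=4DH$.

**Counting.** To describe this list, give the sequence of gates and the sequence of at most $3r$ positions added to $K$. For each capture, also give the number of positions added so far, the visible position, the gate on the walk, and the subgate. The number of descriptions is at most
$$S^D(k+1)^{6r}m^{0.014r}\le m^{0.03r}.$$
By Lemma 6, the probability that any such list is realized is $o(1)$, a contradiction. ∎

### 3.4 Deducing Theorem 1

Put $k'=\min\{k,\lfloor n^{1/2000}\rfloor\}$ and $m=\lfloor n/(k'+1)\rfloor$. Then $m\ge\sqrt n$, $k'\le m^{1/1000}$ and $k'\ge k^{1/2001}$. The problem $\mathrm{LAY}_{m,k'}$ is a special case of $\mathrm{CONN}_{n,k}$.

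To reduce it to PERM, embed all the layers in $[n]$ with $s=1$. Let $\pi_i$ exchange the endpoints of each edge at position $i$ and fix all other points. The image of $s$ follows its path and stays put once that path ends. Pad with identity permutations, and compose the last permutation with the transposition of $t$ and $1$.

Each matrix entry is a constant, an edge variable, or an AND of at most $m$ negated edge variables. So the reduction adds one to the depth. It adds at most $n^3$ nodes to a circuit and multiplies formula size by at most $m$.

For (a), use Proposition 8 with depth $D+1$ and $H=\lfloor(k')^{1/(6D+6)}/20\rfloor$. If $H\ge800$, the original circuit has size at least $n^{H/400}$. Otherwise the trivial bound suffices.

For (b), the reduced formula has size at most $m^{3c}$ and depth $O(\delta\log m/\log c)$. Substituting these bounds into $\Lambda$ gives $m^{O(\delta\log(1/\delta))}$, so the formula is tame for small $\delta$. Apply Proposition 7 with $H=\lceil300c\rceil$. Its hypothesis holds because $c\le\delta\log k$. ∎

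## 4. Proof of Theorem 2

We now place dead ends at every scale. This allows the walk to cross OR gates without any loss in path length.

Put $u=\lfloor(k/2)^{1/d}\rfloor$ and $w=\lfloor n^{1/(6d)}\rfloor$. We may assume $u\ge2$. The hypothesis gives $w\ge n^{1/(7d)}$ and $k(\log n)^d\le w^{7\delta}$. We derive a contradiction from a circuit of depth at most $2d+1$ and size $S\le w^{u/10}$. This suffices, since $w^{u/10}\ge n^{k^{1/d}/(280d)}$.

### 4.1 The graph and its noise

Put $u_1=2$ and $u_2=\dots=u_{d+1}=u$. A *block* of height 0 is an edge between two terminals.

A block of height $i\ge1$ has layers $L_0,\dots,L_{u_i}$. The first and last layers consist of its two terminals. Every other layer consists of $w$ new vertices, called *hubs*. At each *stage* $j\in[u_i]$, every vertex of $L_{j-1}$ is joined to every vertex of $L_j$ by a separate sub-block of height $i-1$.

Let $G$ be a block of height $d+1$ with terminals $s,t$. It has at most $w^{3(d+1)}\le n$ vertices. Its forward $s$–$t$ paths have length $k_0=2u^d\le k$. Set all variables outside $G$ to 0.

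A *random path* through a block chooses a uniform hub in each layer, and then independent random paths through the chosen sub-blocks. A *slot* is a block of positive height together with a nonempty proper interval of its stages. A *random piece* of a slot is the portion of a random path that lies in those stages.

Slots are *separated* if any two of them belong to different blocks or use disjoint hub layers. Put $R=\lfloor\sqrt w\rfloor$ and $\eta=w^{-1/4}$.

**Lemma 9.** There are a graph $B\subseteq G$ and a set of *occupied* hubs, at most $u^2R$ per hub layer, with the following properties.

(i) The vertices $s$ and $t$ are disconnected in $B$, even if directions are ignored.

(ii) Call a piece *free* if the hubs it uses in its slot's block are unoccupied. Fix a node $h$ of the circuit, a set $M$ of at most $k$ edges, and $\ell$ separated slots, where $1\le\ell\le k$. Choose independent random pieces of these slots. With probability at most $\eta^\ell$, the pieces are all free and form a minimal collection whose addition to $B\cup M$ makes $h$ true.

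*Proof.* For each slot choose $R$ random pieces, called *candidates*. Condition the candidates of each block to use distinct hubs of that block. This is possible because $u^2R\le w$.

Put $p=w^{-1/10}/4$. Independently label each candidate *starred* with probability $p$, and otherwise *on* or *off* with equal probability. Let $B$ be the union of the on-candidates. The occupied hubs of a block are those used by its own on-candidates. Let $\mathcal B$ denote the information specifying which candidates are on and what their pieces are.

For (i), we show by induction on height that the terminals of a block are disconnected inside it, provided it contains no edge of an on-candidate of a strictly larger block. This is clear at height 0. At larger height, induction shows that only sub-blocks traversed by the block's own on-candidates can be crossed. Those candidates have disjoint hubs, and none spans all stages. This proves (i).

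For (ii), fix $h$, $M$ and the candidates. Introduce one Boolean variable per candidate. Evaluate $h$ on the union of $M$ and the candidates whose variables are 1. This function has a formula of depth at most $2d+2$ and size at most $S^{2d+1}n^2$, so
$$\Lambda\le C_0(64u\log n)^{2d+2}\le w^{1/10}.$$

The labels form a $p$-random restriction. Put $q=\lceil4k\log n\rceil\le w^{1/10}$, and let $\mathcal D$ be the event that the restricted function has decision-tree depth at least $q$. Fact 4 gives $\Pr[\mathcal D]\le4^{-q}$.

There are at most $S(n^2+1)^k=o(2^q)$ choices of $(h,M)$. By Markov's inequality and a Chernoff bound, we can fix $\mathcal B$ such that:

- $\Pr[\mathcal D\mid\mathcal B]\le2^{-q}$ for all $h$ and $M$;
- every slot has at least $R/4$ candidates that are not on.

Let $Y$ count the tuples of starred candidates, one from each given slot, that form a minimal collection as in (ii).

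If $\mathcal D$ fails, then $Y\le q^\ell$. To see this, run the decision tree on the indicator vector of such a tuple. By minimality it queries every member of the tuple. The tuple is therefore determined by the locations of the $\ell$ answers equal to 1 on a path of length less than $q$. Consequently
$$\mathbb E[Y\mid\mathcal B]\le q^\ell+R^\ell2^{-q}\le(2q)^\ell.$$

Given $\mathcal B$, candidates that are not on and belong to separated slots are independent random pieces conditioned to be free. Each is independently starred with probability at least $p$.

Let $\mu$ be the probability that independent free pieces form a minimal collection. Then $\mathbb E[Y\mid\mathcal B]\ge\mu(pR/4)^\ell$. Hence $\mu\le(8q/(pR))^\ell\le\eta^\ell$, which proves (ii). ∎

### 4.2 The walk

Before applying Lemma 9, merge consecutive AND gates. This increases neither size nor depth. Fix $B$ as in the lemma, and let $x$ be a random path through $G$.

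Call $x$ *free* if it uses no occupied hub. This fails with probability at most $ku^2R/w=o(1)$. For $P\subseteq[k_0]$, let $h\langle P\rangle$ be the value of $h$ on $B$ together with the edges of $x$ at positions in $P$.

The height-$i$ blocks traversed by $x$ divide $[k_0]$ into *$i$-intervals*. Each $i$-interval with $i\ge1$ consists of $u_i$ intervals of height $i-1$, called its *parts*. The parts of its parts are its *cells*.

For an $i$-interval $I$ and a set $P$ disjoint from $I$, call $(g,I,P)$ *critical* if $g\langle P\cup I\rangle=1$ and $g\langle P\cup U\rangle=0$ for every union $U\subsetneq I$ of parts of $I$, including $U=\emptyset$.

An input node is never critical, because $I$ has at least two parts. If an OR gate is critical, then any child true at $P\cup I$ is critical with the same $I$ and $P$.

**Starting point.** If the output gate is an OR, let $g_0$ be that gate. If it is an AND, let $g_0$ be a child that is false on $B$. In both cases $g_0(B)=0$ and $g_0(B\cup x)=1$ for every $x$. Every path down from $g_0$ contains at most $d$ AND gates.

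If $(g_0,[k_0],\emptyset)$ is not critical, some minimal union of parts making $g_0$ true is nonempty and proper. Its maximal intervals correspond to separated slots of $G$. By Lemma 9, the probability that this happens and $x$ is free is at most $\sum_{\ell\ge1}(u^2\eta)^\ell=o(1)$.

**Crossing an AND gate.** Suppose $(g,I,P)$ is critical, $g$ is an AND gate, and $I$ has height at least 2. A *run* starts with $U_1=\emptyset$ and repeats the following steps.

1. Let $h_j$ be the first child of $g$ that is false at $P\cup U_j$.
2. Choose a minimal union $Z_j$ of cells in $I\setminus U_j$ such that $h_j\langle P\cup U_j\cup Z_j\rangle=1$. It exists because $h_j$ is true at $P\cup I$, and it is nonempty.
3. If $Z_j$ contains a whole part $I'$, stop *successfully*. Otherwise obtain $U_{j+1}$ by adding to $U_j$ all parts that meet $Z_j$. Stop if $U_{j+1}=I$.

On success, minimality shows that
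$$\bigl(h_j,\ I',\ P\cup U_j\cup(Z_j\setminus I')\bigr) \tag{2}$$
is critical.

A *fragment* is a maximal interval of cells of some $Z_j$ inside a part not wholly contained in $Z_j$. The *weight* of a run is its number of fragments. An unsuccessful run has a fragment in every part, so its weight is at least $u$.

The *shape* of a run is the sequence $(Z_j)$. There are at most $u^{3u+3\ell}$ shapes of weight $\ell$. Indeed, it suffices to specify for each part the step that meets it, if any, and whether it is whole, and then to specify each fragment.

Fix $g,I,P$ and a shape of weight $\ell$. We claim that
$$\Pr[x\text{ is free and this shape occurs in a run}]\le\eta^\ell. \tag{3}$$
Condition on everything about $x$ except its paths through the $u$ sub-blocks corresponding to the parts of $I$. These paths are independent.

At step $j$, expose the paths in $U_j$ and in the whole parts of $Z_j$. This determines $h_j$ and all planted edges at $P\cup U_j\cup Z_j$ outside the fragments of $Z_j$. Those fragments are independent random pieces of separated slots. They must be free and form a minimal collection making $h_j$ true. Lemma 9 gives a factor $\eta$ for each fragment. Multiplying over the steps proves (3).

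**The union bound.** Let $\mathcal C$ consist of the pairs $(I,P)$ obtainable from $([k_0],\emptyset)$ by at most $d-1$ moves of the form (2), using shapes of weight less than $u$. This set does not depend on $x$. Each move has at most $u^{7u}$ choices, so $|\mathcal C|\le k^{7u}$.

Since $k\le w^{1/100}$, the probability that $x$ is free and some AND gate has a run of weight at least $u$ at a pair in $\mathcal C$ is at most
$$Sk^{7u}\sum_{\ell\ge u}(u^6\eta)^\ell\le2S(k^{13}\eta)^u\le2w^{-u/50}=o(1).$$

We can therefore fix a free $x$ for which $(g_0,[k_0],\emptyset)$ is critical and no such run exists. Walk down from $g_0$, preserving criticality. An OR gate leaves $I$ and $P$ unchanged. At an AND gate the run has weight less than $u$, so it succeeds, and we use (2).

The height of $I$ starts at $d+1$ and decreases by one at each of at most $d$ AND gates. We therefore reach a critical input node, a contradiction. ∎

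## 5. Proof of Theorem 3

View an input as $k$ perfect matchings between consecutive layers of $N$ vertices. Two edges *meet* if they are at the same position and share an endpoint.

A *term* is a set of pairwise non-meeting edges. It is true when all its edges are present. A *$b$-DNF* is an OR of terms with at most $b$ edges each. A function is *$b$-simple* if both it and its negation are $b$-DNFs on permutation inputs. Literals are 1-simple.

Given $u\le k$ and $N'$, define a random restriction as follows. Choose a uniform input $\Gamma$ and $N'$ of its $N$ full-length paths uniformly without replacement. Call these paths *live*, and label them $1,\dots,N'$. A *live pair* is a possible edge whose position is divisible by $u$ and whose endpoints both lie on live paths. All edges of $\Gamma$ that are not live pairs are *fixed*.

The remaining input consists of $\lfloor k/u\rfloor$ permutations of the labels. Their product describes where the live paths lead. Restrictions preserve $b$-simplicity.

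**Lemma 10.** Let $N'$ be sufficiently large, let $b,q,k\le N'\le N^{1/200}$, and let $u=4b+1\le k$. The random restriction of a $b$-DNF is $2q$-simple with probability at least $1-N^{-q/4}$.

*Proof.* **A query process.** Order the terms. On an input $\tau$ to the restricted function, maintain a set $A$ of edges of $\tau$, initially empty. A term is *viable* if each of its edges is fixed, belongs to $A$, or is a live pair meeting no edge of $A$.

If no term is viable, $A$ certifies the value 0. Otherwise let $T_j$ be the first viable term, and let $\sigma_j$ be its live pairs outside $A$. If $\sigma_j$ is empty, $A$ certifies the value 1. Otherwise add to $A$ the set $\alpha_j$ of edges of $\tau$ that meet $\sigma_j$, and continue. Note that $|\alpha_j|\le2|\sigma_j|$.

If $\sum_j|\sigma_j|<q$ for every $\tau$, the restricted function is $2q$-simple. Otherwise there is an execution with
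$$q\le\ell=\sum_{j\le r}|\sigma_j|<q+b$$
for some $r$. Form a *record* describing $\sigma_1,\dots,\sigma_r$ and $\alpha_1,\dots,\alpha_{r-1}$ by positions and labels. There are at most $(2kN'^4)^\ell\le N'^{6\ell}$ possibilities.

The edges of $\sigma=\bigcup_j\sigma_j$ are pairwise non-meeting. Extend them, by a fixed rule, to a permutation of the labels at each position divisible by $u$. Together with the fixed edges, this gives an input $\Gamma'$.

For a fixed record and fixed starting vertices of the live paths, the map $\Gamma\mapsto\Gamma'$ is a bijection. Its inverse follows the live paths and undoes the specified label permutations. From now on, live paths are taken in $\Gamma'$.

**Cutting the live paths.** *Mark* every edge of $\Gamma'$ that meets $\sigma\cup\alpha_1\cup\dots\cup\alpha_{r-1}$. At most $3\ell$ edges are marked. The record determines the position of each and the live path containing it. Let $p$ be the number of live paths with a marked edge.

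Between consecutive marked edges on a live path there are at least $4b$ fixed edges. Whenever possible, select one that is not in $T_1\cup\dots\cup T_r$ as a *cut edge*. These terms contain at most $b\ell$ edges altogether, so at most $\ell/4$ such stretches receive no cut edge.

Add the positions of the cut edges to the record, specifying them for each stretch. There are now at most $N'^{10\ell}$ records.

If there are $c$ cut edges, removing them divides the $p$ paths into $p+c\le3\ell$ *segments*. Call a segment *private* if it has exactly one marked edge and that edge belongs to $\sigma$. At least $\ell/2$ segments are private.

For each cut edge $(a,a')$, choose a *partner* edge $(z,z')$ of $\Gamma'$ at the same position. Partners must be distinct, lie on no live path, and belong to none of $T_1,\dots,T_r$. There are at least $(N/2)^c$ choices. Replace each such pair by the *new edges* $(a,z')$ and $(z,a')$. Call the resulting input $\Gamma^*$.

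Every segment is a path in $\Gamma^*$, and every new edge is incident to exactly one segment. Given $\Gamma^*$ and the record, one vertex of a segment determines the whole segment.

**Decoding.** Give a decoder the record, $\Gamma^*$, and the first vertex of every non-private segment. We show that a short sequence of hints locates all the private segments.

Suppose the segments containing $\sigma_1,\dots,\sigma_{j-1}$ are known. No edge of $\sigma_j\cup\dots\cup\sigma_r$ meets $A=\alpha_1\cup\dots\cup\alpha_{j-1}$. Hence every marked edge meeting $A$ lies on a known segment, and the decoder knows $A$.

Call a term *eligible* if each of its edges either belongs to $A$, or satisfies all of the following:

- it belongs to $\Gamma^*$;
- it meets no edge of $A$;
- it is not a new edge incident to a known segment.

The decoder can test eligibility. The term $T_j$ is eligible, because it contains no cut edge or partner. Consider the first eligible term.

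If this term is $T_j$, hints identify the edges of $\sigma_j$ within it. The decoder locates their segments and proceeds to $j+1$.

Otherwise the term precedes $T_j$, so it is not viable at step $j$. An eligible term with no new edge would be viable. It must therefore contain a new edge, which is incident to an unknown segment. A hint identifies this edge, the segment, and the relevant end. The decoder locates that segment and tries again.

At most $2\ell$ hints are needed. Each specifies an index within a term, one of at most $3\ell$ segments, and two bits. There are thus at most $N'^{7\ell}$ hint sequences. Once all segments are known, the decoder undoes the swaps. It recovers $\Gamma'$, the $p$ marked paths, and the partners.

**Counting.** Fix a record. Let $\varphi$ be the probability that a restriction admits an execution with this record, and let $\Omega$ be the set of all inputs.

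By the bijection above, at least $\varphi|\Omega|(N/2)^p$ distinct pairs consisting of $\Gamma'$ and the ordered starts of the marked paths arise. For each pair, fix one restriction and execution producing it. Decoding shows that
$$\varphi|\Omega|(N/2)^{p+c}\le|\Omega|\,N^{p+c-\ell/2}N'^{7\ell}.$$
Thus $\varphi\le2^{3\ell}N'^{7\ell}N^{-\ell/2}$. Summing over records and over $\ell$ bounds the failure probability by
$$\sum_{\ell\ge q}N'^{18\ell}N^{-\ell/2}\le N^{-q/4}.\qquad∎$$

**Proof of Theorem 3.** Put $N_0=n$ and $N_{i+1}=\lfloor N_i^{1/200}\rfloor$. Then $N_d=n^{\Omega_d(1)}$. Choose $\delta_d$ small enough that $2k\le N_d$.

Suppose PERM has a circuit of depth at most $d+1$ and size $S$. By relabeling, we obtain for every pair $(a,a')$ a circuit testing whether the product sends $a$ to $a'$. Together these circuits have at most $n^2S$ nodes.

Let $q$ be the least integer with $N_d^{q/4}>n^2S$. Since $S\ge n-2$, we have $q=O_d(\log S/\log n)$. It suffices to prove $q\ge k^{1/d}/15$. Suppose otherwise. Then $2q\le N_d$, and
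$$k_d:=\left\lfloor\frac{k}{5(8q+1)^{d-1}}\right\rfloor>2q.$$

Apply $d$ successive restrictions, reducing the layer size from $N_{i-1}$ to $N_i$ in round $i$. Use $b=1$ in the first round and $b=2q$ afterwards.

Before round $i$, every node of depth less than $i$ is $b$-simple. Hence every gate of depth $i$, or its negation, is a $b$-DNF. By Lemma 10 and a union bound, some restriction makes all these gates $2q$-simple.

After $d$ rounds, one of the $n^2$ circuits computes $\mathrm{PERM}_{N_d,k_d}$, and its output or the negation of its output is a $2q$-DNF. Every term of this DNF misses one of the $k_d$ positions.

Such a term cannot determine the answer. Complete the other permutations consistently with it, and then choose the permutation at the missed position to obtain either answer. This is a contradiction. ∎
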